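\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathfrak{k}}

\title[Rigidity of hypersurfaces of symmetric spaces]
{Isometric and conformal rigidity of hypersurfaces of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the isometrically deformable hypersurfaces of all irreducible symmetric spaces of nonconstant curvature and dimension at least $15$, including those of rank one and two. Ruled real hypersurfaces of complex space forms have deformations depending on one function of one variable. Every hypersurface without a ruled open part is rigid, whatever its second fundamental form, and the induced metric also determines the ambient symmetric space. In dimension at least $55$ the same conclusions follow, up to scale, from the conformal class of the induced metric alone. The results are local and extend to reducible spaces under a condition on the normal vector.
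\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

The Gauss and Codazzi equations of a hypersurface of a symmetric space depend on the position of the normal vector relative to the ambient curvature tensor. This makes it hard to decide what the induced metric says about the hypersurface, and the question has mostly been studied for special metrics. Li, Vrancken, Wang and Yao \cite{LVWY} classified the hypersurfaces of $\mathbb S^2\times\mathbb S^2$ with constant sectional curvature, and later those of $\mathbb H^2\times\mathbb H^2$ \cite{LVWY2}. Kim, Nikolayevsky and Tojeiro treated all products of two space forms \cite{KNT1}, and then classified the locally symmetric hypersurfaces of all symmetric spaces \cite{KNT2}. Nikolayevsky and Park \cite{NP} found the Einstein hypersurfaces of irreducible symmetric spaces. These works reveal some striking failures of uniqueness. By \cite{LVWY}, the solutions of the sinh-Gordon equation give an infinite-dimensional family of local isometric immersions of one round $3$-sphere into $\mathbb S^2\times\mathbb S^2$. By \cite{NP}, there is a similar family for $\C P^2$ in $\mathrm{SU}(3)/\mathrm{SO}(3)$.

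The underlying problem is to determine when an \emph{arbitrary} metric has two noncongruent realizations as a hypersurface. In Euclidean space the answer is classical (see \cite{DT}). A hypersurface whose shape operator has rank at least $3$ is rigid by the Beez--Killing theorem, the deformable hypersurfaces were described by Sbrana and Cartan, and Cartan proved conformal analogues. In $\C P^m$, rigidity theorems were obtained by Takagi and his collaborators \cite{Ta,ST,TKK} under conditions on the shape operator. Recently Jimenez and Tojeiro \cite{JT} studied the deformable hypersurfaces of the conformally flat products $\mathbb H^k\times\mathbb S^{n-k+1}$. In this paper we solve both the isometric and the conformal problem for all irreducible symmetric spaces of nonconstant curvature, with finitely many exceptions up to scale.

To state the results we need an invariant and some examples. Manifolds are smooth and connected, and symmetric spaces are simply connected. If $\xi\ne0$ is a tangent vector of a symmetric space with curvature tensor $R$, we put
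$$
\tau(\xi)=\max_{Y\perp\xi}\ \rk\big(R(\cdot,\cdot,Y,\xi)|_{\xi^\perp}\big).
$$
This even integer vanishes in a real space form. It will take the place of the rank of the shape operator. The following hypersurfaces are not rigid.

\begin{itemize}
\item[(i)] The hypersurface $M_0=\{(p,q)\in\mathbb S^m\times\mathbb S^m\,|\,\langle p,q\rangle=0\}$ (cf. \cite{Ur}) has the isometries $(p,q)\mapsto(p\cos t+q\sin t,\,q\cos t-p\sin t)$, which in general do not extend to $\mathbb S^m\times\mathbb S^m$. Its shape operator has rank $2m-2$, while $\tau=2$.

\item[(ii)] Write the $8$-dimensional space $\mathrm{SL}(3,\C)/\mathrm{SU}(3)$ as a solvable group with Lie algebra $\mathfrak a\oplus\mathfrak g_\alpha\oplus\mathfrak g_\beta\oplus\mathfrak g_{\alpha+\beta}$. Take the subgroup of codimension one with normal $\xi\in\mathfrak a$, where $(\alpha+\beta)(\xi)=0$ (cf. \cite[Example 1]{NP}). The action of $\mathrm{SU}(2)$ on $\mathfrak g_\alpha\oplus\mathfrak g_\beta=\C^2$ gives isometric automorphisms of this subgroup. In general they do not preserve its shape operator $\operatorname{ad}\xi$, even up to sign.

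\item[(iii)] We call a hypersurface $f$ \emph{ruled} if its unit normal $\xi$ is tangent to a de Rham factor $\C P^m$ or $\C H^m$, $m\geq2$, and its second fundamental form $A$ vanishes on $\{\xi,J\xi\}^\perp$ (cf. \cite{Ki}). It is then foliated by open parts of totally geodesic complex hyperplanes, multiplied by the other factors. Let $t$ be a local parameter of the leaves and put $e=J\xi$. Let $\mathcal K_t$ be the Killing field which vanishes on the leaf $t$ and satisfies $\bar\nabla_e\mathcal K_t=\xi$ there. For any function $\sigma(t)$, define ambient isometries $\psi_t$ by $\partial_t\psi_t=\sigma(t)(\psi_t)_*\mathcal K_t$, and put
\begin{equation}\label{eqn:bend}
f_\sigma(x)=\psi_{t(x)}(f(x)).
\end{equation}
Then $df_\sigma=(\psi_t)_*df$, so $f_\sigma$ is isometric to $f$. Its second fundamental form is $A+\sigma\,dt\otimes\langle e,\cdot\rangle$.
\end{itemize}

Our first result says that only the last example survives when $\tau$ is not small.

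\begin{theorem}\label{thm:1.1}
Let $f:M^n\to\bar M^{n+1}$ be an isometric immersion into a symmetric space, whose normal satisfies $\tau(\xi)\geq10$ everywhere. This holds for every hypersurface if $\bar M$ is irreducible, of nonconstant curvature and of dimension at least $15$. Let $f':M^n\to\bar M'$ be an isometric immersion into any symmetric space of dimension $n+1$. Then $\bar M'$ is isometric to $\bar M$. Moreover:
\begin{enumerate}
\item[(1)] If no open part of $f$ is ruled, then $f'=\Psi\circ f$ for an isometry $\Psi:\bar M\to\bar M'$.
\item[(2)] In general, near each point of an open dense subset, either $f'$ is congruent to $f$, or $f$ is ruled and $f'$ is congruent to one of the immersions \eqref{eqn:bend}.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) In particular, every hypersurface of a quaternionic space form, a Cayley plane, a complex quadric or a Grassmannian of rank at least two is rigid, provided that the ambient dimension is at least $15$. In these spaces, an intrinsically homogeneous hypersurface is therefore an orbit of a group of ambient isometries.

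(ii) In a reducible space, $\tau(\xi)\ge10$ holds if $\xi$ has a nonzero component in an irreducible factor as in the theorem, or in six nonflat factors (Lemma \ref{lem:tau}). Thus the flexibility found in \cite{LVWY} disappears in $(\mathbb S^2)^k$ once six components of the normal are nonzero.
\end{remark}

Our second result replaces the metric by its conformal class.

\begin{theorem}\label{thm:1.2}
Let $f:M^n\to\bar M^{n+1}$ be an isometric immersion into a symmetric space. Assume that its normal has everywhere a nonzero component in a de Rham factor of nonconstant curvature and dimension at least $55$. Then every conformal immersion $f'$ of $M$ into a symmetric space $\bar M'$ of dimension $n+1$ has constant conformal factor, so that Theorem \ref{thm:1.1} applies after rescaling $\bar M'$. In particular, if no open part of $f$ is ruled, then $f'=\Psi\circ f$ for a homothety $\Psi:\bar M\to\bar M'$.
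\end{theorem}

\begin{remark}
(i) It follows that no open part of such a hypersurface is conformal to a locally symmetric space or to a Euclidean hypersurface.

(ii) Examples (i) and (ii) show that lower bounds for $\tau$ and for the dimension are needed. We do not claim that $10$, $15$ and $55$ are optimal; by Example (ii), the number $15$ cannot be lowered below $9$. We do not classify the deformations with $\tau\le8$, which include all those in $\mathbb S^2\times\mathbb S^2$.
\end{remark}

Section \ref{sect:2} contains a lower bound for $\tau$ and the basic equations for a pair of immersions. In Section \ref{sect:3} we classify the pairs whose second fundamental forms differ by a form of rank at most one. In Section \ref{sect:4} we exclude all other pairs and prove the two theorems. As in the Tsinghua principle used in \cite{LVWY}, and as in \cite{NP}, we obtain algebraic information by differentiating the structure equations. The main observation is that the derivative of the Gauss equation forces a certain polynomial $1$-form to vanish on the complex cone of common asymptotic vectors of the two immersions. The exterior derivative of this form is $4R(\cdot,\cdot,Y,\xi)$, and this bounds $\tau$.

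\section{Preliminaries}\label{sect:2}

\subsection{The invariant $\tau$ of a symmetric space}\label{sect:2.1}~

We refer to \cite{He} for the following facts. Let $W$ be a tangent space of a symmetric space. The holonomy algebra $\kk$ is spanned by the operators $R(v,w)$ and annihilates $R$. A $\kk$-invariant subspace of $W$ is a sum of nonflat de Rham factors and of a subspace of the flat factor. The curvature operator is semidefinite on each factor, so $R(v,w)w=0$ implies $R(v,w)=0$.

A subspace is \emph{isotropic} for a bilinear form if the form vanishes identically on it. We shall often use that a form with an isotropic subspace of codimension $k$ has rank at most $2k$.

\begin{lemma}\label{lem:tau}
We have $\tau(\xi)\le2\dim\kk\xi$. If $\xi_1\ne0$ is the component of $\xi$ in a de Rham factor, then $\tau(\xi)\ge\tau(\xi_1)$. If $\xi$ has nonzero components in $k$ nonflat factors, then $\tau(\xi)\ge2k-2$.
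\end{lemma}
\begin{proof}
If $z,z'\perp\kk\xi$, then $R(z,\xi)=R(z',\xi)=0$, so $R(z,z')\xi=0$ by the Bianchi identity. This gives the first assertion. The second follows by restriction to the factor. For the third, choose $Y\perp\xi$ such that $R(Y,\xi)$ is nonzero on each of the $k$ factors. Its rank is at least $2k$, and drops by at most $2$ on a hyperplane.
\end{proof}

\begin{proposition}\label{prop:dim}
Let $k\ge5$. In an irreducible symmetric space of nonconstant curvature and dimension $N\ge k(k+1)/2$, we have $\tau(\xi)\ge2k$ for all $\xi\ne0$.
\end{proposition}
\begin{proof}
By duality we may assume that the space is of noncompact type, with Cartan decomposition $\mathfrak g=\kk\oplus\mathfrak p$ and involution $\theta$. Choose a Cartan subspace $\mathfrak a\ni\xi$. For a restricted root $\beta$ such that $2\beta$ is not a root, let $d_\beta$ be the sum of the multiplicities of the positive roots $\gamma\ne\pm\beta$ which are not orthogonal to $\beta$.

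Take $0\ne E\in\mathfrak g_\beta$ and put $Y=E-\theta E$, $\kappa=E+\theta E$. Then $[\xi,Y]=\beta(\xi)\kappa$. In the complexification of the algebra $\mathfrak{sl}_2$ generated by $E$ and $\theta E$, the element $\kappa$ is conjugate to a multiple of the coroot $H_\beta$. If $\gamma$ is not parallel to $\beta$, then $\bigoplus_i\mathfrak g_{\gamma+i\beta}$ is an $\mathfrak{sl}_2$-module, so $\kappa$ and $H_\beta$ have the same rank on it. The map $1-\theta$ embeds this module $\kappa$-equivariantly in $\mathfrak p\cap\mathfrak a^\perp$. Similarly, $\kappa$ is invertible on $\mathfrak g_{\beta/2}\oplus\mathfrak g_{-\beta/2}$. Hence $\kappa$ has rank $d_\beta$ on an invariant subspace of $\mathfrak p$ orthogonal to $\mathfrak a$ and $Y$. Also, $\langle[\kappa,H],Y\rangle$ is a nonzero multiple of $\beta(H)$ for $H\in\mathfrak a$. Since the Weyl orbit of $\beta$ spans $\mathfrak a^*$, we obtain
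\begin{equation}\label{eqn:root}
\tau(\xi)\ge d_\beta,\qquad\text{and}\qquad \tau(\xi)\ge d_\beta+2\ \text{ if $\beta$ is neither orthogonal nor parallel to $\xi$.}
\end{equation}
If the orbit of $\beta$ contains two roots at angle $\pi/3$, the second bound therefore holds for every $\xi$.

Suppose that $\tau(\xi)\le2k-2$. Put $j=d_\beta/2$ and consider the following root systems.
\begin{itemize}
\item For $A_\ell$, $\ell\ge2$, with multiplicity $m$, we have $j=m(\ell-1)$ and $2N=3j+2+2m+j(j+2)/m$. For $1\le m\le j$ this is largest at $m=1$.
\item For $B_\ell,C_\ell,BC_\ell,D_\ell$, $\ell\ge3$, let $m$ be the multiplicity of $\beta=e_1-e_2$, and $m'$ the sum of those of $e_1$ and $2e_1$. Then $j=2(\ell-2)m+m'$ and $N=\ell(1+(\ell-1)m+m')\le\ell(j+1)$, with $2\ell\le j+4$.
\item For $E_6,E_7,E_8$, the pair $(j,N)$ is $(10m,6+36m)$, $(16m,7+63m)$, $(28m,8+120m)$. For $F_4$ it is $(4m+3m',4+12m+12m')$. Here $j\ge7$ and $N\le5j$.
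\end{itemize}
In all these cases $j\le k-2$ and $2N\le(j+1)(j+4)<k(k+1)$, a contradiction. For $G_2$ we have $N\le14$.

For $B_2$ and $BC_2$, with $m,m'$ as above, the two orbits give $d_\beta=2m'$ and $d_\beta\ge2m$, and the second bound in \eqref{eqn:root} applies to at least one of them. So $N=2+2m+2m'\le4k-4$. This forces $k=5$ and $\{m,m'\}=\{3,4\}$. The space is then the dual of $\mathrm{Sp}(4)/\mathrm{Sp}(2)^2$, with $\mathfrak p$ the quaternionic $2\times2$ matrices, and by \eqref{eqn:root} we may take $\xi=E_{11}$. But $[E_{11},E_{12}]$ acts as right multiplication by an invertible matrix, so $\tau(\xi)\ge14$.

In the complex and quaternionic spaces of rank one, \eqref{eqn:root} gives $N\le2k+2$, which is impossible. For the Cayley plane $N=16$ and $k=5$. Here $[\xi,\mathfrak p]$ contains the orthogonal complement of $\mathfrak{spin}(8)$ in $\mathfrak{spin}(9)$, whose nonzero elements are invertible in the spin representation. Again $\tau(\xi)\ge14$.
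\end{proof}

\subsection{Hypersurfaces of symmetric spaces}\label{sect:2.2}~

For a symmetric bilinear form $F$ we write $FY=F(Y,\cdot)$, and we identify $F$ with its quadratic form. The product of two covectors is understood in this sense. For a covector $\alpha$ and symmetric forms $F,G$, put
$$
(\alpha\wedge F)(X,Y,Z)=\alpha(X)F(Y,Z)-\alpha(Y)F(X,Z),\qquad
2(F\bullet G)(\cdot,\cdot,\cdot,v)=Fv\wedge G+Gv\wedge F.
$$
Let $C$ be a $3$-tensor which is skew in its first two arguments and has zero cyclic sum. It is determined by the values $C(Z,Y,Y)$. For a covector $w$, let $w\cdot C$ be the algebraic curvature tensor with
$$
(w\cdot C)(Y,Z,Z,Y)=w(Y)C(Y,Z,Z)+w(Z)C(Z,Y,Y).
$$
It vanishes on $\ker w$, and
\begin{equation}\label{eqn:prod}
w\cdot(\alpha\wedge F)=2F\bullet(w\alpha).
\end{equation}

Let $f:M\to\bar M$ be a hypersurface with local unit normal $\xi$. Put $V=TM$ and $W=f^*T\bar M=V\oplus\R\xi$, and write $\bar\nabla_XY=\nabla_XY+A(X,Y)\xi$. Let $R^V$ be the restriction to $V$ of $R(X,Y,Z,v)=\langle R(X,Y)Z,v\rangle$. On $V$ define
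$$
C=R(\cdot,\cdot,\cdot,\xi),\qquad C_Y=C(\cdot,\cdot,Y),\qquad \mathcal J=R(\xi,\cdot,\cdot,\xi).
$$
Thus $\tau(\xi)=\max_Y\rk C_Y$. The Gauss and Codazzi equations are
\begin{equation}\label{eqn:GC}
R^M=R^V+A\bullet A,\qquad C=d^\nabla A,
\end{equation}
where $d^\nabla A(X,Y,Z)=(\nabla_XA)(Y,Z)-(\nabla_YA)(X,Z)$. From $\bar\nabla R=0$ we get
\begin{equation}\label{eqn:der}
\nabla_XR^V=2\,AX\cdot C,\qquad \nabla_XC=AX\wedge\mathcal J-R^V(\cdot,\cdot,\cdot,AX).
\end{equation}

\subsection{Pairs of isometric immersions}\label{sect:2.3}~

Let $f':M\to\bar M'$ be a second isometric immersion of codimension one, whose data carry a prime. We identify $f'^*T\bar M'$ with $W$ by the identity of $V$ and $\xi'\mapsto\xi$, and put
$$
D=R-R',\qquad S=A'-A,\qquad T=A'+A.
$$
Replacing $\xi'$ by $-\xi'$ interchanges $S$ and $-T$. We have
\begin{equation}\label{eqn:D}
D^V=S\bullet T,\qquad D(\cdot,\cdot,\cdot,\xi)|_V=-d^\nabla S,\qquad \bar\nabla'_X=\bar\nabla_X+\kappa_{SX},
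\end{equation}
where $\kappa_vw=\langle v,w\rangle\xi-\langle\xi,w\rangle v$. The following congruence criterion is standard.

\begin{lemma}\label{lem:cong}
Suppose that a bundle isometry $\Phi:f^*T\bar M\to f'^*T\bar M'$ with $\Phi\,df=df'$ preserves the ambient curvature tensors and the normal-valued second fundamental forms. Then $f'=\Psi\circ f$ for an isometry $\Psi$.
\end{lemma}
\begin{proof}
By Cartan's theorem there is an isometry $\Psi$ whose differential at one point $f(x_0)$ is $\Phi_{x_0}$. Since $\Phi$ is parallel, the images under $\Psi\circ f$ and $f'$ of a curve starting at $x_0$ have the same development. Hence they coincide.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $F,G$ be symmetric and $K,L$ arbitrary bilinear forms over $\R$ or $\C$.
\begin{enumerate}
\item[(1)] If $\alpha\wedge F=0$ and $\alpha\ne0$, then $F$ is a multiple of $\alpha^2$. If $F\bullet G=0$ and $\rk G\ge3$, then $F=0$.
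\item[(2)] Suppose that $F(Y,Y)L(Y,Z)=F(Y,Z)L(Y,Y)$ identically. If $\rk F\ge2$, then $L$ is a multiple of $F$. If $F=\pm y^2\neq0$, then $L=k\otimes y$ for a covector $k$.
\item[(3)] Suppose that, identically,
\begin{equation}\label{eqn:K}
K(X,Z)K(Y,Y)+K(X,Y)\big(K(Y,Z)-2K(Z,Y)\big)=0.
\end{equation}
Then $K$ is symmetric of rank at most one.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first assertion is immediate. For the second, contract on a $3$-dimensional subspace on which $G$ is nondegenerate. Such subspaces are dense.

(2) For generic $Y$ we have $L(Y,\cdot)=c(Y)FY$. This settles rank one. By additivity, $c(Y)=c(Y')$ for generic $Y,Y'$ with $FY,FY'$ independent, which settles the other case.

(3) Taking $X=Y$ gives $K(Y,Y)(K(Y,Z)-K(Z,Y))=0$, so $K$ is skew or symmetric. If it is skew, \eqref{eqn:K} gives $K=0$. If it is symmetric, \eqref{eqn:K} reads $K(X,Z)K(Y,Y)=K(X,Y)K(Y,Z)$.
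\end{proof}

\section{Pairs of hypersurfaces with $\rk S\le1$}\label{sect:3}

Throughout this section $\tau(\xi)\ge10$ and $\rk S\le1$. We pass to an open subset on which $S$ and the restriction of $A$ to $U=\ker S$ have constant rank.

\begin{lemma}\label{lem:N}
At each point there is a subspace $N\subset V$ of codimension at most $4$ such that $D(Z,v)=0$ for all $Z\in N$ and $v\in V$.
\end{lemma}
\begin{proof}
If $S=0$, take $N=V$. Otherwise $S=s\langle e,\cdot\rangle^2$ with $|e|=1$ and $s\ne0$. In this proof $X,Y,Z$ lie in $U$, and $K(X,Y)=\langle\nabla_Xe,Y\rangle$. By \eqref{eqn:D}, we have $\bar\nabla_XD=0$, the tensor $D$ vanishes when three of its arguments lie in $U$, and
\begin{equation}\label{eqn:comp}
\begin{gathered}
D(e,Y,Z,e)=sA(Y,Z),\qquad D(e,Y,Z,\xi)=sK(Y,Z),\\
D(Y,Z,e,\xi)=s\big(K(Z,Y)-K(Y,Z)\big).
\end{gathered}
\end{equation}
The component of $\bar\nabla_XY$ orthogonal to $U$ is $A(X,Y)\xi-K(X,Y)e$. Differentiating $D(Z,Y,Y,e)=0$ in the direction $Y$ therefore gives
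\begin{equation}\label{eqn:L}
A(Y,Y)L(Y,Z)=A(Y,Z)L(Y,Y),\qquad L(Y,Z):=3K(Y,Z)-K(Z,Y).
\end{equation}
Note that $8K(Y,Z)=3L(Y,Z)+L(Z,Y)$.

{\bf Case 1}: $\rk A|_U\ge2$. We show that this case does not occur. By Lemma \ref{lem:lin}(2), $K=cA|_U$ for a function $c$. So $U$ is integrable and $D(Y,Z)=0$. Put
$$
\zeta=\frac{\xi-ce}{\sqrt{1+c^2}},\qquad \eta=\frac{e+c\xi}{\sqrt{1+c^2}},\qquad A_0=\sqrt{1+c^2}\,A|_U.
$$
The leaves of $U$ have second fundamental form $A_0\zeta$ in $\bar M$. Differentiating $D(Y,Z)=0$ gives $A_0(X,Y)D(\zeta,Z)=A_0(X,Z)D(\zeta,Y)$. Since $\rk A_0\ge2$, we get $D(\zeta,Z)=0$. Differentiating again gives $\langle\bar\nabla_X\zeta,\eta\rangle D(\eta,Z)=0$.

By \eqref{eqn:comp}, the form $F=D(\eta,\cdot,\cdot,\eta)$ restricts on $U$ to $\lambda A_0$ with $\lambda\ne0$. Hence $\langle\bar\nabla_X\zeta,\eta\rangle=0$, so $\eta$ and $F$ are parallel along the leaves. For the connection $\nabla^0$ of a leaf this gives
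$$
(\nabla^0_X(\lambda A_0))(Y,Z)=A_0(X,Y)F(\zeta,Z)+A_0(X,Z)F(\zeta,Y).
$$
Thus $d^{\nabla^0}A_0=\alpha\wedge A_0$ for a covector $\alpha$ on $U$. The Codazzi equation of the leaf and $R(Y,Z)\eta=0$ now give $R(Y,Z)\xi=0$ for $Y,Z\in\ker\alpha$. So $\tau(\xi)\le4$, a contradiction.

{\bf Case 2}: $\rk A|_U\le1$. If $A|_U=\pm y^2\ne0$, then $L=k\otimes y$ by \eqref{eqn:L}. If $A|_U=0$, then differentiating $D(Z,Y,Y,\xi)=0$ in the direction $X$ gives \eqref{eqn:K}, so $K$ is symmetric of rank at most one. In both cases there is a subspace $N_1$ of codimension at most $2$ in $U$ which lies in the kernel of $A|_U$ and in both kernels of $K$. By \eqref{eqn:comp}, the subspace $N=\{Z\in N_1\,|\,D(Z,e,e,\xi)=0\}$ has the required property.
\end{proof}

\begin{theorem}\label{thm:3.2}
There is a nonempty open subset on which $D=0$ and either
\begin{enumerate}
\item[(1)] $S=0$; or
\item[(2)] $f$ is ruled and $f'$ is congruent to one of the immersions \eqref{eqn:bend}.
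\end{enumerate}
\end{theorem}
\begin{proof}
We first work at one point, and put $\mathcal N=\{w\in W\,|\,D(w,\cdot)=0\}$. If $D(v,w)=0$, then $R(v,w)=R'(v,w)$ annihilates both $R$ and $R'$, hence also $D$.

Apply this to $\kappa=R(Z_0,v)$ with $Z_0\in N$ and $v\in V$. Evaluating $\kappa\cdot D=0$ on $Z,Z'\in N$ gives
$$
\langle\kappa Z,\xi\rangle D(Z',\xi)=\langle\kappa Z',\xi\rangle D(Z,\xi).
$$
Since $\tau(\xi)\ge10$, we have $C(N,N,V)\ne0$. By the Bianchi identity $C(N,V,N)\ne0$, so we can choose $\kappa$ such that $\langle\kappa\,\cdot,\xi\rangle$ is nonzero on $N$. Its kernel is a hyperplane of $N$ contained in $\mathcal N$. Using $C(N,N,V)\ne0$ again, we conclude that
\begin{equation}\label{eqn:nz}
R(\mathcal N,W)\xi\ne0.
\end{equation}

The operators $R(\mathcal N,W)$ annihilate $D$, so they preserve $\mathcal N$. By pair symmetry, $R(v,w)w=0$ for $w\in\mathcal N$ and $v\perp\mathcal N$. Hence $R(\mathcal N^\perp,\mathcal N)=R'(\mathcal N^\perp,\mathcal N)=0$. So $\mathcal N$ is invariant under both holonomy algebras, and $R=R'$ on it. By \eqref{eqn:nz}, $\mathcal N$ contains a nonflat de Rham factor $W_1$ of both $R$ and $R'$ which is not orthogonal to $\xi$.

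There are finitely many factors. On a smaller open set, $W_1$ is therefore a subbundle which, together with $R_1=R|_{W_1}$, is parallel for both $\bar\nabla$ and $\bar\nabla'$. Since $W=V+\mathcal N$, the tensor $D$ vanishes as soon as $D^V$ does. This settles the case $S=0$.

Let $S=s\langle e,\cdot\rangle^2\ne0$. By \eqref{eqn:D}, the infinitesimal rotation $\kappa_e$ of the plane $\Pi=\operatorname{span}\{e,\xi\}$ preserves $W_1$ and annihilates $R_1$. As $\xi\not\perp W_1$, we have $\Pi\subset W_1\subset\mathcal N$. Then \eqref{eqn:comp} gives $A|_U=0$, so $D^V=0$ and $D=0$.

The isotropy algebra $\kk_1$ of the factor contains $\kappa_e$. The eigenspaces of $(\operatorname{ad}\kappa_e)^2$ split it as $\kk^+\oplus\kk^-$, where $\kk^+$ preserves $\Pi$ and $\kk^-$ interchanges $\Pi$ and $W_1\cap\Pi^\perp$. Since $[\kappa_e,\kk^-]=\kk^-$, we have $\kk^-e=\kk^-\xi$. So $\Pi+\kk^-\xi$ is $\kk_1$-invariant and equals $W_1$. Thus the isotropy group is transitive on the unit sphere, and the factor has rank one.

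The Killing field defined by $\kappa_e$ vanishes on a totally geodesic submanifold of codimension two. In rank one, only real and complex space forms have such submanifolds \cite[Theorem 1.2]{BO}, and the real ones have $\tau=0$. So the factor is $\C P^m$ or $\C H^m$. As $\kappa_e$ is complex linear, we may take $e=J\xi$, and $f$ is ruled.

Finally, $D=0$ gives $K=0$ and $d^\nabla S=0$, which means that $s\langle e,\cdot\rangle$ is closed. Locally it equals $\sigma(t)\,dt$. By Lemma \ref{lem:cong}, $f'$ is congruent to $f_\sigma$.
\end{proof}

\section{Proofs of Theorem \ref{thm:1.1} and Theorem \ref{thm:1.2}}\label{sect:4}

We show that all pairs not covered by Section \ref{sect:3} satisfy $\tau(\xi)\le8$. By a \emph{member of the pencil} we mean a form $aA+a'A'$ with $(a,a')\in\C^2\setminus\{0\}$. Let $r$ be the codimension of $U_0=\ker A\cap\ker A'$ in $V$. Tensors are extended complex multilinearly whenever null vectors are used.

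Define
$$
Q(Y;Z,Z')=(\nabla_YA)(Z,Z')+C(Y,Z,Z')+C(Y,Z',Z),\qquad b_Y=Q(Y;Y,\cdot).
$$
We regard $b$ as a $1$-form with quadratic coefficients on the vector space $V$. For a symmetric form $F$ and any tensor $Q$ symmetric in its last two arguments, consider the quadratic form
$$
\Lambda_Y(F,Q)=F(Y,Y)\,Q(Y;\cdot,\cdot)+Q(Y;Y,Y)\,F-2\,FY\;Q(Y;Y,\cdot).
$$

\begin{lemma}\label{lem:key}
For every $Y\in V$ we have $\Lambda_Y(A,Q)=\Lambda_Y(A',Q')$ and $(db)_Y=4C_Y$.
\end{lemma}
\begin{proof}
By \eqref{eqn:GC} and \eqref{eqn:der},
\begin{equation}\label{eqn:dG}
\nabla_XR^M=2\,AX\cdot C+2\,A\bullet\nabla_XA.
\end{equation}
Expanding, we find $(\nabla_YR^M)(Y,Z,Z,Y)=\Lambda_Y(A,Q)(Z,Z)$, and the left side is intrinsic. By the Codazzi equation and the Bianchi identity,
\begin{equation}\label{eqn:db}
(db)_Y(Z,Z')=Q(Z;Z',Y)-Q(Z';Z,Y)=4C(Z,Z',Y).\qedhere
\end{equation}
\end{proof}

\begin{proposition}\label{prop:A}
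If at some point $r\ge5$ and all members of the pencil have rank at least $2$, then $\tau(\xi)\le8$ at that point.
\end{proposition}
\begin{proof}
We complexify $V$. It suffices to prove $\rk C_Y\le8$ for $Y$ in a nonempty open set. For a basis $G,B$ of the pencil, Lemma \ref{lem:key} takes the form
\begin{equation}\label{eqn:syz}
\Lambda_Y(G,Q_1)+\Lambda_Y(B,Q_2)=0,
\end{equation}
and $Q$ is a linear combination of $Q_1$ and $Q_2$. Put $b_i=Q_i(Y;Y,\cdot)$ and $p_i=Q_i(Y;Y,Y)$. If $Y$ is null for both $G$ and $B$, then
\begin{equation}\label{eqn:cone}
p_1G+p_2B=2\,GY\,b_1+2\,BY\,b_2.
\end{equation}
Where $GY$ and $BY$ are independent, the common null cone is a manifold with tangent space $T_Y=\ker GY\cap\ker BY$.

\smallskip
{\bf Case I}. All members have rank at least $3$.

Let $\Sigma$ be the open part of this manifold on which $G|_{T_Y}$ and $B|_{T_Y}$ are independent.

{\bf Claim.} $\Sigma$ is not empty.

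Suppose first that some member has rank at least $5$. Then only finitely many members, up to scale, have rank at most $4$. The vectors $Y$ for which $GY,BY$ are dependent fill the kernels of the members, a set of codimension at least $3$. So they do not exhaust the common null cone. If $\Sigma$ were empty, one member $F$ of rank $3$ or $4$ would vanish on $T_Y$ for all $Y$ in an open part of the manifold. The isotropic subspaces of codimension two of $F$ form one or two foliations of the smooth part of its null cone. Since $Y\in T_Y$, an open part of the manifold would be open in one of these subspaces. That subspace would be isotropic for all members, so all would have rank at most $4$, a contradiction.

Suppose next that all members have rank at most $4$. By Kronecker's normal form \cite[Ch.~XII]{Ga}, the pair $(G,B)$ on $V/U_0$ is the direct sum of a pair with a nondegenerate linear combination and of blocks
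$$
L_k=\Big(\sum_{i=1}^kx_iy_i,\ \sum_{i=1}^kx_iy_{i+1}\Big),\qquad k\ge1,
$$
which have $2k+1$ variables and rank $2k$. As $r\ge5$, the pair contains $L_1$ or equals $L_2$. In the first case it is $(x_1y_1+q_1,\,x_1y_2+q_2)$, where $q_1,q_2$ are independent because no member has rank $2$. Then $\partial_{x_1}\in\Sigma$. In the second case take $Y=\partial_{x_1}+\partial_{y_3}$. The restrictions to $T_Y$ are $-x_2^2$ and $x_2(y_3-x_1)$, so $Y\in\Sigma$. This proves the Claim.

For $Y\in\Sigma$, restricting \eqref{eqn:cone} to $T_Y$ gives $p_1=p_2=0$. Unique factorization then gives $b_1\in\C\,BY$ and $b_2\in\C\,GY$. So $b$ pulls back to zero on $\Sigma$, and so does $db$. Hence $T_Y$ is isotropic for $C_Y$, and $\rk C_Y\le4$.

Choose $Z\in T_Y$ such that $GZ,BZ$ are independent on $T_Y$, and a curve $Y(t)$ in $\Sigma$ through $Y$ with velocity $Z$. For small $t\ne0$ the covectors $GY,BY,GY(t),BY(t)$ are independent, so $T_Y+T_{Y(t)}=V$. Thus $\Sigma+\Sigma$ contains an open set, on which $\rk C_Y\le8$.

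\smallskip
{\bf Case II}. Some member has rank $2$.

Take it to be $B=x_1x_2$, and put $H_i=\ker x_i$ and $U=H_1\cap H_2$. The space of covectors $G(U)$ has dimension $r-2\ge3$.

Suppose that $\rk G|_{H_1}\ge3$. Let $\Sigma_1$ be the set of $G$-null vectors $Y\in H_1$ with $GY|_{H_1}\ne0$ and $x_2(Y)\ne0$. It spans $H_1$. For $Y\in\Sigma_1$ we have $2BY=x_2(Y)x_1$ and $G|_{T_Y}\ne0$. So \eqref{eqn:cone} gives successively
$$
p_1=0,\qquad b_1=\mu x_1,\qquad x_2(Y)b_2=p_2x_2-2\mu\,GY
$$
for a scalar $\mu$. The pullback of $b$ to $\Sigma_1$ is therefore a function times $dx_2$, and
\begin{equation}\label{eqn:iso}
U\cap\ker GY\ \text{ is isotropic for } C_Y.
\end{equation}
If $\rk G|_{H_2}\ge3$, the same holds on the analogous set $\Sigma_2$.

Suppose that both ranks are at least $3$. The covectors $GY|_U$, $Y\in\Sigma_i$, are not all zero for either $i$, and together they span a space of dimension at least $3$. So there are $Y_i\in\Sigma_i$ with $GY_1|_U,GY_2|_U$ independent. Then $T_{Y_1}+T_{Y_2}=V$, and $\Sigma_1+\Sigma_2$ contains an open set. By \eqref{eqn:iso}, $C_Y$ has an isotropic subspace of codimension at most $4$ for $Y$ in this set.

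It remains to consider the case $\rk G|_{H_1}\le2$. Since $\dim G(U)\ge3$, this rank is $2$ and $G(H_1)=G(U)$. So there is $e\in H_1$ with $Ge=0$ and $x_2(e)=1$. Then $V=H_2\oplus\C e$ and $\rk G|_{H_2}=\rk G\ge3$. The set $\Sigma_2+\Sigma_2$ has interior in $H_2$. In view of \eqref{eqn:iso}, it suffices to show that $U$ is isotropic for $C_e$.

Put $L(Y,Z)=Q_1(Y;Z,e)$, and evaluate \eqref{eqn:syz} on $(e,Z)$. For $Y,Z\in H_1$ we get $G(Y,Y)L(Y,Z)=G(Y,Z)L(Y,Y)$. By Lemma \ref{lem:lin}(2), $L=cG+x_1\otimes m+m'\otimes x_1$ for some covectors $m,m'$. For $Y\in V$ and $Z\in U$ we get, after division by $x_1(Y)$,
$$
G(Y,Y)m(Z)-G(Y,Z)(m+m')(Y)+x_2(Y)Q_2(Y;Z,e)-\tfrac12Q_2(Y;Y,Z)=0.
$$
Replace $Y$ by $Y+te$ with $Y\in U$. The coefficient of $t$ gives
$$
Q_2(Y;Z,e)=Q_2(e;Y,Z)+2(m+m')(e)\,G(Y,Z).
$$
So both forms $Q_i(\cdot\,;\cdot,e)$ are symmetric on $U$, and $C_e|_U=0$ by \eqref{eqn:db}.
\end{proof}

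\begin{proposition}\label{prop:B}
Suppose that on an open set $r\ge5$, both $S$ and $T$ have rank at least $2$, and at each point some member of the pencil has rank at most $1$. Then $\tau(\xi)\le8$ somewhere.
\end{proposition}
\begin{proof}
As $r\geq5$, the coefficients of this member are unique up to scale, and hence can be taken real. On a smaller open set their ratio is a root of constant multiplicity of a $2\times2$ minor, so it is smooth. The argument below bounds $\tau$ for both immersions, so we may interchange them. Thus, with $c=\cosh\phi$ and $s=\sinh\phi$ for a smooth function $\phi$, we may assume that $B=cA-sA'$ has constant rank at most one. Put
$$
G=cA'-sA,\qquad C^B=cC-sC',\qquad C^G=cC'-sC,\qquad U=\ker B.
$$
Then $D^V=G\bullet G$, $\dim G(U)\ge4$ and $\rk G|_U\ge3$. By \eqref{eqn:GC} and \eqref{eqn:der},
\begin{equation}\label{eqn:E}
G\bullet\nabla_XG+GX\cdot C^G=BX\cdot C^B,\qquad C^B=d^\nabla B+d\phi\wedge G.
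\end{equation}

{\bf Step 1}. Let $Y$ be $G$-null with $GY\ne0$. For $X\in U\cap\ker GY$ and $Z\in\ker GY$, the first equation in \eqref{eqn:E} gives
$$
\tfrac12(\nabla_XG)(Y,Y)\,G(Z,Z)+G(X,Z)\,C^G(Z,Y,Y)=0.
$$
The restrictions of these $GX$ to $\ker GY$ form a space of dimension at least $2$. So one of them is nonzero and has $(\nabla_XG)(Y,Y)=0$. Hence $C^G(\cdot,Y,Y)=-\alpha(Y)GY$, where $\alpha$ is regular and homogeneous of degree one on the smooth part of the null cone. A quadric cone of rank at least $3$ is normal, so $\alpha$ is the restriction of a covector. Then $C^G(Z,Y,Y)+\alpha(Y)G(Y,Z)=G(Y,Y)m(Z)$ for all $Y,Z$ and some covector $m$, and $Z=Y$ gives $m=\alpha$. With \eqref{eqn:prod}, \eqref{eqn:E} and Lemma \ref{lem:lin}(1), we obtain
\begin{equation}\label{eqn:CG}
C^G=\alpha\wedge G,\qquad \nabla_XG=-2\,\alpha\,GX\quad\text{for }X\in U.
\end{equation}
Consequently each of $C,C'$ has the form $\alpha'\wedge G+\lambda\,d^\nabla B$. If $B=0$, we are done.

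Let $B=\pm x^2\ne0$ and $\Theta=d^\nabla(x^2)$, that is,
\begin{equation}\label{eqn:Theta}
\Theta(Z,Y,v)=dx(Z,Y)x(v)+x(Y)(\nabla_Zx)(v)-x(Z)(\nabla_Yx)(v).
\end{equation}
It suffices to find a subspace $H'$ of codimension at most $2$ in $U$ which is isotropic for $dx$. Indeed, $H'\cap\ker\alpha'$ is then isotropic for every $C_v$, and has codimension at most $4$ in $V$.

{\bf Step 2}. Put $K(X,Y)=(\nabla_Xx)(Y)$ on $U$. Taking $X\notin U$ in \eqref{eqn:E}, and using \eqref{eqn:prod} and \eqref{eqn:CG}, we get $x\cdot\Theta=G\bullet F$ for a symmetric form $F$. If $Y\in U$ is $G$-null with $GY|_U\ne0$, this gives
$$
-x(Z)^2K(Y,Y)=\tfrac12F(Y,Y)G(Z,Z),\qquad Z\in\ker GY.
$$
On $\ker GY$ the form $G$ has rank at least $2$, and $x\ne0$. Hence $K(Y,Y)=0$. It follows that $K=kG+\Omega$ on $U$, where $k$ is a scalar and $\Omega=\frac12dx|_U$.

{\bf Step 3}. We may assume that $\Omega\ne0$. Choose $X\in U$ with $G(X,X)\ne0$ and $\Omega(X,\cdot)\ne0$. Put $H=U\cap\ker GX$ and $h=K(X,\cdot)|_H$, which is nonzero. Since $AX=sGX$ and $A'X=cGX$, \eqref{eqn:der} gives
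$$
\nabla_XC^B=cs\,GX\wedge(\mathcal J-\mathcal J')-cs\,(G\bullet G)(\cdot,\cdot,\cdot,GX)-X(\phi)\,C^G.
$$
By \eqref{eqn:E} and \eqref{eqn:CG}, the restriction of $\nabla_X\Theta$ to $H$ is therefore of the form $\alpha''\wedge G$. On the other hand, \eqref{eqn:Theta} gives, for $Y,Z\in H$,
$$
(\nabla_X\Theta)(Z,Y,Y)=3h(Y)\Omega(Z,Y)-k(h\wedge G)(Z,Y,Y).
$$
So there is a covector $\beta$ on $H$ with
$$
h(Y)\Omega(Z,Y)=\beta(Z)G(Y,Y)-\beta(Y)G(Y,Z).
$$
Let $H'=\ker\beta$. If $h|_{H'}\ne0$, then $\Omega|_{H'}=0$. Otherwise $\beta=\mu h$, and $\Omega(Z,Y)=-\mu G(Y,Z)$ for $Z\in H'$ and $Y\in H$. Then $\Omega|_{H'}$ is both skew and symmetric, so it vanishes again.
\end{proof}

\begin{proposition}\label{prop:C}
Suppose that on an open set $r\le4$ is constant, and both $S$ and $T$ have rank at least $2$. Then $\tau(\xi)\le8$ there.
\end{proposition}
\begin{proof}
For $X,Y,Z\in U_0$, let $h(X,Y)$ be the component of $\nabla_XY$ orthogonal to $U_0$. For a member $F$ with constant coefficients and $v\in V$ we have
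\begin{equation}\label{eqn:h}
d^\nabla F(v,Y,Z)=F(v,h(Y,Z)),\qquad d^\nabla F(Y,Z,v)=F\big(v,h(Z,Y)-h(Y,Z)\big).
\end{equation}
If $h$ is symmetric, then $U_0$ is isotropic for every $C_v$, and we are done. Suppose that $v=h(Y_0,Z_0)-h(Z_0,Y_0)\ne0$ at some point.

By \eqref{eqn:der}, the tensors $D^V$ and $d^\nabla F$ are parallel along $U_0$. Differentiating $D^V(\cdot,\cdot,\cdot,Y)=0$ gives $D^V(\cdot,\cdot,\cdot,v)=0$, that is,
\begin{equation}\label{eqn:v}
Sv\wedge T+Tv\wedge S=0.
\end{equation}
If $F=x^2$ at the point, then differentiating $d^\nabla F(Z,Y,Y)=0$ along $X$ and using \eqref{eqn:h} shows that $K=x\circ h$ satisfies \eqref{eqn:K}. By Lemma \ref{lem:lin}(3), $x(v)=0$. Thus $v$ lies in the kernel of every member of rank at most one.

If $Sv,Tv$ are independent, \eqref{eqn:v} gives $U_0=\ker Sv\cap\ker Tv$. Then $S\bullet T$ is a curvature tensor on the plane $V/U_0$ which is annihilated by $v$, so it is zero. On that plane $\det(S+tT)=\det S+t^2\det T$ has two distinct roots. So the pencil is spanned by members of rank at most one, and $v\in U_0$, a contradiction.

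If $Sv,Tv$ are dependent, both are nonzero by \eqref{eqn:v} and Lemma \ref{lem:lin}(1). Write $Tv=\lambda Sv$. Then $Sv\wedge(T+\lambda S)=0$, so $T+\lambda S$ has rank at most one. But $(T+\lambda S)v=2Tv\ne0$, again a contradiction.
\end{proof}

\noindent{\bf Completion of the proof of Theorem \ref{thm:1.1}}.

The assertion about dimension $15$ is Proposition \ref{prop:dim} with $k=5$. The points where both $S$ and $T$ have rank at least $2$ form an open set. If it were nonempty, it would contain an open set satisfying the hypotheses of one of Propositions \ref{prop:A}--\ref{prop:C}, contrary to $\tau(\xi)\ge10$. So every nonempty open set contains another on which $\rk S\le1$, for a suitable choice of $\xi'$. Theorem \ref{thm:3.2} and Lemma \ref{lem:cong} now give (2). Since $D=0$ at some point, $\bar M'$ is isometric to $\bar M$.

Suppose that no open part of $f$ is ruled. At each $x\in M$ there are two linear isometries $\Phi_x$ with $\Phi_x\,df=df'$, and they form a double covering of $M$. Those which preserve the ambient curvature tensors and the normal-valued second fundamental forms form a closed subset. By Theorem \ref{thm:3.2} its projection is dense, hence equal to $M$. It cannot contain both points of a fibre, since this would give $C=C'=-C$. So it is a smooth section of the covering, and Lemma \ref{lem:cong} gives (1). \qed

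\medskip
\noindent{\bf Completion of the proof of Theorem \ref{thm:1.2}}.

Let $g$ and $g'=e^{2u}g$ be the induced metrics, and suppose that $X=\operatorname{grad}_gu\ne0$ at some point. The curvature tensors satisfy $R^{g'}=e^{2u}(R^g+g\bullet L)$ for a symmetric form $L$. For this particular $X$, the connections satisfy $\nabla'_XY=\nabla_XY+|X|^2Y$. Hence
$$
e^{-2u}\nabla'_XR^{g'}=\nabla_XR^g-2|X|^2R^g+g\bullet L_1
$$
for a symmetric form $L_1$. Insert \eqref{eqn:dG} for each immersion, and the Gauss equation for $f$. On $V_0=\ker AX\cap\ker A'X$ we obtain
$$
R=g\bullet F_1+A\bullet F_2+A'\bullet F_3
$$
with symmetric forms $F_i$. For $Y,Z\in V_0$, the common kernel in $V_0$ of $gY,gZ,AY,AZ,A'Y,A'Z$ is therefore isotropic for $R(Y,Z)$. It has codimension at most $9$ in $W$, so
\begin{equation}\label{eqn:18}
\rk R(Y,Z)\le18.
\end{equation}

Let $W_1$ be the given factor and $\kk_1$ its holonomy algebra. By Proposition \ref{prop:dim} with $k=10$, we have $\tau\ge20$ on $W_1\setminus\{0\}$. Put $V_1=V_0\cap W_1$. Let $E$ be its orthogonal complement in $W_1$, so that $\dim E\le3$, and let $\pi$ be the projection onto $E$. For $Y,Z\in V_1$ consider
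$$
P_{Y,Z}:\kk_1\to E\oplus E,\qquad \kappa\mapsto(\pi\kappa Y,\pi\kappa Z).
$$
We use Moore's regular element argument \cite{Mo}. Choose $(Y,Z)$ such that $P=P_{Y,Z}$ has maximal rank. Then $P_{Y',Z'}(\ker P)\subset\operatorname{im}P$ for all $Y',Z'\in V_1$, since otherwise $P+tP_{Y',Z'}$ would have larger rank for small $t\neq0$.

Suppose that $P$ is not onto. Take $(\nu,\nu')\ne0$ orthogonal to its image, say with $\nu\ne0$. Then $\kappa\nu\in E\cap\nu^\perp$ for all $\kappa\in\ker P$, and $\ker P$ has codimension at most $5$. So $\dim\kk_1\nu\le7$, and Lemma \ref{lem:tau} gives $\tau(\nu)\le14$, which is impossible.

Thus $P$ is onto, and the translates of $V_1\times V_1$ by the holonomy group contain an open subset of $W_1\times W_1$. So \eqref{eqn:18} holds for all $Y,Z\in W_1$, contradicting $\tau\ge20$. Hence $u$ is constant. By Lemma \ref{lem:tau} we have $\tau(\xi)\ge20$, and Theorem \ref{thm:1.1} applies after rescaling $\bar M'$. \qed

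\end{document}
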